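\documentclass[10pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\good}{\mathbf{1}_{\mathrm{good}}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}
\title{A mobility edge for small eigenfunctions on random hyperbolic surfaces with many cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}
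\maketitle

\begin{abstract}
We show that the small eigenfunctions of a Weil--Petersson random hyperbolic surface of genus $g$ with $g^{\alpha}$ cusps undergo an Anderson transition as $g\to\infty$. For $\alpha<1$ close to $1$, the mobility edge is exactly $(2\alpha-1)(2-2\alpha)$. Below it, almost every eigenfunction is localized near a single short geodesic. Between it and $\frac14$, almost every eigenfunction is delocalized. For a random closed surface punctured at independent points, we obtain the phase diagram in $(0,\frac14)$ for all $\frac12<\alpha<1$.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

\subsection{Overview of main results}

Hide and Thomas \cite{HT1} proved that a random sphere with many cusps has many small eigenvalues, and traced them to short geodesics that bound two cusps. The same mechanism operates in large genus $g$ once the number $n$ of cusps is much larger than $\sqrt g$ \cite{SW,Wang}. There are then of order $n^2/g$ pairs of pants with two cusps and a boundary of bounded length. Each of them, when completed by a funnel, has exactly one eigenvalue below $\frac14$. In this paper we ask whether the eigenfunctions of the surface stay on the pairs of pants that produce them. The answer depends on the eigenvalue.

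Fix $\frac12<\alpha<1$, let $n=\lfloor g^\alpha\rfloor$, and set
\[
\lambda_c(\alpha)=\begin{cases}\frac14&\text{if }\alpha\le\frac34,\\ (2\alpha-1)(2-2\alpha)&\text{if }\alpha>\frac34.\end{cases}
\]
For $X\in\mathcal M_{g,n}$, let $\psi_j$ be real orthonormal eigenfunctions for the eigenvalues $\lambda_j<\frac14$. Throughout, $I\subset(0,\frac14)$ is a compact interval with non-empty interior and $N_I$ is the number of eigenvalues in $I$. We will see that $N_I\geq cn^2/g$ with probability tending to $1$. We measure localization by
\[
\mathcal L_r(I)=\frac1{N_I}\sum_{\lambda_j\in I}\ \sup_{x\in X}\int_{B_X(x,r)}\psi_j^2\ \in[0,1].
\]

\begin{thm}\label{thm:main}
There is an absolute constant $\lambda_*>0$ such that the following hold as $g\to\infty$, for $X$ sampled from the Weil--Petersson probability measure on $\mathcal M_{g,n}$.
\begin{enumerate}
\item If $I\subset(0,\min\{\lambda_c(\alpha),\lambda_*\})$, then $\mathcal L_{r_g}(I)\to1$ in probability for every sequence $r_g\to\infty$. The balls can be centred on geodesics that bound two cusps.
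\item If $I\subset(\lambda_c(\alpha),\frac14)$, then $\mathcal L_r(I)\to0$ in probability for every fixed $r$.
\end{enumerate}
\end{thm}

Since $\lambda_c(\alpha)\to0$ as $\alpha\to1$, the two statements meet.

\begin{cor}
There is $\alpha_*<1$ such that, for $\alpha_*<\alpha<1$, all but a vanishing proportion of the eigenfunctions are localized in each interval $I$ below $(2\alpha-1)(2-2\alpha)$, and delocalized in each interval $I$ above it.
\end{cor}

The constant $\lambda_*$ enters only through a lower bound for the spectral gap of the closed surface obtained by filling in the cusps. It disappears when that gap is known to be almost $\frac14$.

\begin{thm}\label{thm:iid}
Let $Y\in\mathcal M_g$ be Weil--Petersson random. Remove $n$ independent points, uniformly distributed for the area measure, and give the result its complete hyperbolic metric. Then Theorem \ref{thm:main} holds for this surface with $\lambda_*$ replaced by $\frac14$.
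\end{thm}

\begin{rem}
The value of $\lambda_c$ has a heuristic explanation. A bound state with eigenvalue $s(1-s)$, $s>\frac12$, decays like $e^{-s\cdot\text{distance}}$. Two typical pairs of pants are at distance about $\log g$, so their coupling is $g^{-s}$. The eigenvalue spacing is $g/n^2=g^{1-2\alpha}$. The two balance at $s=2\alpha-1$.
\end{rem}

\begin{rem}
In the Weil--Petersson model we do not treat the range $\lambda_*\le\lambda<\lambda_c(\alpha)$, which is non-empty when $\alpha$ is not close to $1$. We expect localization there. The delocalization statement comes with no rate, and we make no claim about equidistribution.
\end{rem}

The proofs compare $X$ with the surface in which one cluster of cusps has been filled in. They rest on three ingredients. The first is a bound on the Jacobian of the forgetful map (Lemma \ref{lem:insert}), which replaces independence. The second is a Wegner estimate for moving punctures (Proposition \ref{prop:wegner}). No monotonicity is available, and we use Sard's theorem instead. The third is a pair of $L^q$ estimates. For $q>1/s$ a solution is controlled by its values near the cusps (Lemma \ref{lem:dom}). For $q<1/s$ it is controlled by its values at typical points (Proposition \ref{prop:typical}). The exponent $1/s$ separating them determines the edge.

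\subsection{Relations to existing work}

Previous work with many cusps is mainly about eigenvalues. Hide and Thomas obtained linearly many small eigenvalues in fixed genus \cite{HT2}, and then for every surface with $g=O(n)$ \cite{HT3}. Shen and Wu \cite{SW} showed that the spectral gap tends to $0$ when $\sqrt g\ll n\ll g$. For $n=o(\sqrt g)$ it tends to $\frac14$, by Huang \cite{Huang} and by He, Hide, Macera, Thomas, Wu and Zhang \cite{He}.

The closest work is that of Wang et al.\ \cite{Wang}. They match the low spectrum with the bound states of two-cusp pants. They obtain Poisson laws at $n\asymp\sqrt g$ and for the lowest eigenvalues in some larger ranges, and limiting spectral measures in fixed windows. Trial functions identify individual eigenfunctions only when their error is smaller than the spacing, which fails near the transition studied here. Delocalization results for random closed surfaces, such as \cite{GLST}, concern a different regime.

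Mobility edges have been proved or located for trees \cite{AW,AL}, Erd\H os--R\'enyi graphs \cite{ADK} and L\'evy matrices \cite{ABL}. See \cite{BO} for hyperbolic lattices and \cite{LPV} for random metrics. We know of no earlier example for the Laplacian of a constant curvature metric. Our localization argument is related to the moment method of Aizenman and Molchanov \cite{AM}. The delocalization mechanism is the resonant tunnelling of Aizenman and Warzel \cite{AW}, and the heuristic above resembles that of the L\'evy--Rosenzweig--Porter model \cite{BT}. The first moment argument in Section \ref{sec:sub} follows Mirzakhani \cite{Mi13}, and comparing a cusped surface with its filling goes back to Brooks \cite{Br}.

\section{Background}

We write $N=2g-2+n$ and $M=n^2/g$. The Laplacian $\Delta$ is non-negative. Implied constants may depend on $\alpha$, on $I$ and on parameters fixed earlier in an argument, but never on $g$. We abbreviate ``with probability tending to $1$'' to a.a.s. We treat the two models together, and call them the first and the second model.

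\subsection{Volume bounds}

We use Mirzakhani's integration formula \cite{Mi07} and the bounds \cite[Lemma 3.2]{Mi13}
\[
V_{h,m}(\mathbf x)\le e^{\sum x_i/2}V_{h,m},\quad V_{h,m+1}\asymp(2h-2+m)V_{h,m},\quad V_{h-1,m+2}\le CV_{h,m},
\]
where $C=1$ if $m\ge2$. Also $V_{h,m}\asymp(2h-3+m)!\,(4\pi^2)^{2h}h^{-1/2}$ for $m\le3$ and $h\geq2$ \cite[Theorem 1.2]{MZ}. Adding punctures and trading them for genus gives, with absolute constants,
\begin{equation}\label{eq:vol}
\begin{aligned}
V_{h,m}&\le C(4\pi^2)^kk!&&\text{if }2h-2+m=k,\\
V_{h,m}&\le(C/g)^kV_{g,n}&&\text{if }2h-2+m=N-k,\ 1\le k\le N/2,\ h\le g,\\
V_{g,n}&\ge C^{-n-1}g^{-2}(4\pi^2)^NN!.
\end{aligned}
\end{equation}

\subsection{Filling in the cusps}

Write $X=Y\setminus\cP$, where $Y$ is a closed Riemann surface with its hyperbolic metric and $\cP$ is the set of punctures. \emph{Distances and balls refer to $Y$ unless stated otherwise.} Let $\rho_X$ be the area density of $X$ and $\mu_X$ its area measure. By the Schwarz lemma, filling in punctures decreases $\rho_X$, and $\rho_X\le\coth^2(r/2)\rho_Y$ at distance at least $r$ from $\cP$. The function $\sigma=\frac12\log(\rho_X/\rho_Y)$ satisfies
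\begin{equation}\label{eq:liouville}
(\Delta_Y\sigma)\mu_Y=\mu_Y-\mu_X+2\pi\sum_{p\in\cP}\delta_p .
\end{equation}
The Dirichlet form $D$ is conformally invariant, and by Hardy's inequality in the cusps its domain is $H^1(Y)$ for every $\cP$. So changing $\cP$ changes only the measure.

Given $P\subset\cP$, we call $X^c=X\cup P$ the \emph{cavity}. Its objects carry a superscript $c$, and we put $\nu=\mu_X-\mu^c\ge0$.

A \emph{subsurface} has geodesic boundary. Straightening the boundary of a domain $A$ gives a subsurface $\Sigma$, which may be empty or the whole surface, with
\begin{equation}\label{eq:straight}
\ell(\partial\Sigma)\le\ell(\partial A),\qquad\bigl|\area A-2\pi|\chi(\Sigma)|\bigr|\le\ell(\partial A).
\end{equation}
This is the isoperimetric inequality in $\mathbb H$ and its cyclic quotients. If $A$ is connected, then so is $\Sigma$.

\subsection{Model surfaces}

A \emph{model} is $\DD\setminus F$ or $\mathbb C\setminus F$, with $F$ finite and non-empty and with its complete hyperbolic metric. Its spectrum below $\frac14$ is discrete. The models $\DD\setminus\{0\}$ and $\mathbb C\setminus\{0,1\}$ have no eigenvalue in $(0,\frac14)$.

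Let $Z_d$ be $\DD$ minus $0$ and the point at distance $d$ on the positive axis. This is a pair of pants with two cusps and a funnel. It has exactly one eigenvalue $\lambda(d)<\frac14$ \cite{Be,BMM}. The eigenfunction $\phi_d>0$ is the Poisson transform of the Patterson--Sullivan measure \cite{Su}. The critical exponent of $Z_d$, which is that of a Hecke group, tends to $1$ as $d\to0$ and to $\frac12$ as $d\to\infty$. So $\lambda(d)$ tends to $0$ and $\frac14$ respectively.

\section{Geometry of the filled surface}

\subsection{Subsurfaces with short boundary}\label{sec:sub}

Fix an integer $k_0>\alpha/(1-\alpha)$. The next result also holds with $n=0$.

\begin{prop}\label{prop:sub}
For each $L\geq1$ there is $\delta>0$ such that a.a.s.\ in $\mathcal M_{g,n}$:
\begin{enumerate}
\item every connected subsurface with $|\chi|\le\delta g$ and boundary length at most $L|\chi|$ has $|\chi|<k_0$ and lies in a disc or an annulus of $Y$;
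\item every subsurface with $|\chi|\le N/2$ has boundary length at least $(|\chi|-n)/20$.
\end{enumerate}
Moreover, for $\Lambda=O(\log g)$, the expected number of simple closed geodesics of $X$ of length at most $\Lambda$ that are essential in $Y$ is $O((\Lambda^2+g^{-1})e^{2\Lambda})$.
\end{prop}

\begin{proof}
Call $\Sigma$ \emph{elementary} if it and its complement are connected and $k=|\chi(\Sigma)|\le N/2$. Suppose it has $n_0\le k+1$ cusps and $b$ boundary curves, of total length at most $\Lambda$. In the integration formula the lengths contribute at most $e^\Lambda\Lambda^{2b}/(2b)!\le e^{2\Lambda}$, and ordering the curves gives a factor $1/b!$. By \eqref{eq:vol}, the expected number of such $\Sigma$ is at most
\[
\tbinom n{n_0}(Ck/g)^ke^{2\Lambda}\qquad\text{and at most}\qquad C^{n+1}g^22^{-k}e^{2\Lambda}.
\]
Put $\theta=\max\{n,k\}/g$. The first bound, summed over $n_0\le k+1$, is at most $(n+1)(C\theta)^ke^{2\Lambda}$. Summed over $n_0\le k-1$, it is at most $Cg^{-1}(C\theta)^{k-1}e^{2\Lambda}$.

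Call $\Sigma$ \emph{trivial} if $k<k_0$ and $n_0\ge k$, so that it is a disc or an annulus in $Y$. Sum the first bound over $k\le\delta g$ with $\Lambda=Lk$, and the second over $k>\delta g$ with $\Lambda=k/10$. For small $\delta$ we find that a.a.s.\ every non-trivial elementary subsurface has boundary length at least $k/10$, and greater than $Lk$ if $k\le\delta g$.

Now let $\Sigma$ be connected with $|\chi|\le N/2$. If all its complementary components have $|\chi|\le N/2$, they are elementary, and $\ell(\partial\Sigma)\ge(N/2-n)/10$. Otherwise the complement $\Sigma'$ of the largest component is elementary, contains $\Sigma$, and has $\partial\Sigma'\subset\partial\Sigma$. This proves 1 after decreasing $\delta$. It also proves 2, since the surfaces $\Sigma'$ attached to disjoint $\Sigma$ are nested or disjoint, so that the trivial ones account for $|\chi|\le n$.

Finally, non-separating geodesics contribute $O(\Lambda^2e^\Lambda)$. A separating geodesic that is essential in $Y$ bounds an elementary subsurface with $n_0\le k-1$.
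\end{proof}

Fix a small $\ep_0>0$. Call $X$ \emph{tame} if $\operatorname{sys}(Y)\ge\ep_0$ and every ball of radius $k_0+2$ contains at most $k_0$ punctures.

\begin{lem}
In both models $X$ is tame with probability at least $1-O(\ep_0^2)-o(1)$. On a tame surface, unit balls have $\mu_X$-measure $O(1)$.
\end{lem}

\begin{proof}
Let $R=k_0+2$. Let $m$ be the largest $\mu_X$-measure of a ball of radius $R$, and $k$ the largest number of punctures in such a ball. Test \eqref{eq:liouville} against a cutoff with bounded Laplacian and use $\sigma\le e^\sigma$. This gives $m\lesssim1+k+\sqrt m$, hence $m\lesssim1+k$.

If $k\geq2$, take a ball with $k$ punctures. By Cauchy--Schwarz, some concentric ball with radius in $[R,R+1]$ has boundary of $X$-length $O(\sqrt k)$. Its straightening has $k-1\le|\chi|\lesssim k\le n$. So $k\le k_0$ a.a.s., by Proposition \ref{prop:sub}. In the second model this bound on $k$ is a union bound.

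A geodesic of length $\ell<\ep_0$ on $Y$ has an annular neighbourhood of modulus $\gtrsim1/\ell$ inside a ball of radius $2$. A sub-annulus of modulus $\gtrsim1/\ell$ is free of punctures. So $X$ has a simple geodesic of length $O(\ell)$ that is essential in $Y$, and the last part of Proposition \ref{prop:sub} applies. In the second model we apply that part to $Y$ itself.
\end{proof}

\subsection{Inserting punctures}

Partition $Y$ into \emph{cells} $B$ of diameter at most $1$, each containing a ball of radius $c(\ep_0)$ about its centre. The partition depends only on $Y$. For a scalar or Hilbert space valued function $u$, put $|u|_B=\|u\|_{L^2(B,\mu_X)}$. For $p\in Y$ and finite $P\subset Y$, put
\[
\omega_p(x)=\sum_{\tilde p}e^{-2\dist(\tilde x,\tilde p)},\qquad\omega_P=\sum_{p\in P}\omega_p,
\]
where $\tilde x$ is a lift of $x$ to $\DD$ and $\tilde p$ runs over the lifts of $p$. These functions are constant up to bounded factors on each cell, and we write $\omega_P(B)$ for the supremum on $B$. On a tame surface, for $P\subset\cP$ and $\frac12<\xi\le1$,
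\begin{equation}\label{eq:omega}
\omega_P\lesssim e^{-\dist(\cdot,P)},\qquad\sum_{\dist(B,p)\ge R}\omega_p(B)^\xi\lesssim e^{-(2\xi-1)R}.
\end{equation}

If $\dist(P,\cP\setminus P)\ge1$, then
\begin{equation}\label{eq:nu}
\nu\lesssim\omega_P\mu_X,\qquad\text{and}\qquad\nu\lesssim\omega_P\mu^c\ \text{ at distance at least $\tfrac12$ from }P.
\end{equation}
Indeed, $\sigma=\frac12\log(\rho_X/\rho^c)$ satisfies $(\Delta_Y+2)\sigma\le0$ off $P$. It is bounded near the other punctures, and it is $O(1)$ at distance $\frac12$ from $P$. Compare it with the Green function of $\Delta_Y+2$, which is of order $\omega_p$ away from its pole $p$.

The \emph{thick part} of $X$ is the set where its injectivity radius is at least a small constant. On a tame surface the thin components lie near the punctures, and each cell meets boundedly many of them.

For $P=(p_1,\dots,p_k)$ in $X^c$, put $X_i=X^c\setminus\{p_1,\dots,p_i\}$ and
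\[
\mathrm dW(P)=\mathrm d\mu_{X_0}(p_1)\cdots\mathrm d\mu_{X_{k-1}}(p_k).
\]
The tame configurations of bounded diameter with $p_1$ in a given cell have $W$-measure $O(1)$. Write $\EE_m$ for expectation in the same model with $m$ punctures.

\begin{lem}\label{lem:insert}
Fix $k$ and let $k\le m\le n$. Let $F(X^c,P)\ge0$ vanish unless $X^c\setminus P$ is tame and $P$ is at distance at least $1$ from the punctures of $X^c$. Then
\[
\EE_m\sum_{P\subset\cP,\,|P|=k}F(X\cup P,P)\lesssim(n/g)^k\,\EE_{m-k}\int F(X^c,P)\dd W(P).
\]
\end{lem}

\begin{proof}
In the second model this follows from $\mu_Y\le\mu_{X_i}$. In the first, $V_{g,m-k}/V_{g,m}\lesssim g^{-k}$. So it suffices to bound the Weil--Petersson volume form at $X=X^c\setminus P$ by a constant times the product of that at $X^c$ and $\mathrm dW$. The Weil--Petersson norm of a tangent vector is the least $L^2$ norm of a Beltrami differential representing it. We bound the Gram determinant of a suitable basis by the product of its horizontal and vertical blocks.

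Let $\beta_j$ be an orthonormal basis of harmonic Beltrami differentials on $X^c$, and put $\mathsf b=\sum|\beta_j|^2$. Viewed on $X$, they lift this basis. Their Gram determinant is at most
\[
\det\Bigl(\delta_{ij}+\int\beta_i\bar\beta_j\dd\nu\Bigr)\le\exp\int\mathsf b\dd\nu .
\]
On the thick part of $X^c$, and within distance $\frac12$ of $P$, the mean value inequality gives $\mathsf b\lesssim1$. On a thin component $T$, expand quadratic differentials in their orthogonal Laurent modes. The zero mode contributes at most $1$ to $\int_T\mathsf b\dd\mu^c$. The norm of every other mode is bounded by a constant times its norm on the adjacent thick annuli. Hence $\int_B\mathsf b\dd\mu^c\lesssim1$ for every cell. By \eqref{eq:omega} and \eqref{eq:nu}, $\int\mathsf b\dd\nu\lesssim1$.

For the vertical block, choose a vector field $v_i$ on $X_{i-1}$ which has unit length at $p_i$, is supported within bounded $X_{i-1}$-distance of $p_i$, and has $|\bar\partial v_i|\lesssim1$. If $p_i$ is in the thick part of $X_{i-1}$, use a bump function. Otherwise cut off, along the axis of the cylinder, a field that is constant in the flat coordinate. The differential $\bar\partial v_i$ represents the motion of each $p_j$ with velocity $v_i(p_j)$, and these velocities form a triangular system. Its $L^2(X)$ norm is $O(1)$, because its support has bounded $\mu_X$-measure. Hadamard's inequality gives the factor $\mathrm dW$.
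\end{proof}

\subsection{Good surfaces}

Fix a small $\ep>0$ and put $R_g=\ep\log g$. Constants $C$ in expressions $g^{C\ep}$ do not depend on $\ep$.

\begin{prop}\label{prop:good}
There are an absolute constant $h_*>0$, an integer $k_1$, a positive function $\delta(L)$ and a sequence $L_g\to\infty$ such that, if $\ep$ is small, a.a.s.\ a tame surface satisfies the following.
\begin{enumerate}
\item[(G1)] The Cheeger constant of $Y$ is at least $h_*$. In the second model, also $\lambda_1(Y)\ge\frac14-L_g^{-1}$.
\item[(G2)] For every integer $L\le L_g$, every subsurface of $Y$ with $1\le|\chi|\le\delta(L)g$ has boundary length at least $L|\chi|$.
\item[(G3)] The ball of radius $100k_1R_g$ about each puncture is embedded in $Y$ and contains at most $k_1$ punctures.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the first model. Every simple multicurve in $Y$ is isotopic to one whose $X$-length is at most a constant times its original $Y$-length. To see this, cover $\cP$ by disjoint embedded discs of radius $\asymp1$ whose outer halves contain no puncture. In each disc, push the multicurve radially away from a random point into the outer half, as in the Federer--Fleming deformation. The expected length grows by a bounded factor. Now (G2) follows from part 1 of Proposition \ref{prop:sub} and a diagonal argument.

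By \eqref{eq:straight} and (G2), for each $\vt>0$ there is $\delta>0$ such that, for large $g$,
\begin{equation}\label{eq:iso}
\ell(\partial A)\ge(1-\vt)\area A\qquad\text{whenever }A\subset Y,\ \area A\le\delta g .
\end{equation}
If $\delta g\le\area A\le\frac12\area Y$, add to $A$ the $1$-neighbourhood of $\cP$. The resulting domain of $X$ has boundary length at most $\coth(\frac12)\ell(\partial A)+O(n)$, and area $\area A+O(n)$. Then \eqref{eq:straight} and part 2 of Proposition \ref{prop:sub} give (G1), with a constant independent of $\alpha$ and $\ep_0$.

The isotopy above and the last part of Proposition \ref{prop:sub} bound the expected number of simple geodesics of $Y$ of length $O(R_g)$ by $g^{C\ep}$. A point of injectivity radius $O(R_g)$ is within $O(R_g)$ of such a geodesic. So a.a.s.\ these points have total area at most $g^{C\ep}$. Split $\cP$ into the components of the relation $\dist\le1$, each of size at most $k_0$. By Lemma \ref{lem:insert}, the probability that some component meets this set is $O(g^{C\ep}n/g)+o(1)$. Applying the lemma $j$ times, the probability that $j$ components lie in a ball of area $g^{(1-\alpha)/2}$ is $O(n\,g^{-(j-1)(1-\alpha)/2})$. Take $j$ large, $k_1=jk_0$, and then $\ep$ small. This gives (G3).

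In the second model, apply Proposition \ref{prop:sub} directly to $Y$. The spectral gap in (G1) is the theorem of Anantharaman and Monk \cite{AnMo}.
\end{proof}

A tame surface satisfying (G1)--(G3) is \emph{good}. Filling in punctures preserves goodness. Since $\ep_0$ is arbitrary, it suffices to work on this event. We set $\lambda_*=\min\{\frac1{50},\frac{h_*^2}{32}\}$, so that $\lambda_1(Y)\ge8\lambda_*$ by Cheeger's inequality.

A puncture is \emph{exceptional} if two others lie within distance $20R_g$ of it. By Lemma \ref{lem:insert}, on good surfaces the expected number of exceptional punctures is $O(g^{C\ep}Mn/g)=o(M)$. A \emph{pair} consists of two punctures at distance $d\le R_g$, with no others within distance $10R_g$. We describe it by $d$ and the frame $\gamma$ based at the first puncture and pointing towards the second. A frame is also a covering map $\gamma:\DD\to Y$. For $d$ in a compact subset of $(0,\infty)$, the measure $W$ is at most a constant times Haar measure in $\gamma$ times Lebesgue measure in $d$.

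\section{Local spectral estimates}

From now on $X$ is good, and all energies $E$ lie in a fixed compact subset of $(0,\frac14)$.

\subsection{Compactness}

Let $T$ be a thin component, and let $T_r$ be its part at $X$-distance at least $r\ge1$ from the thick part. The bottom of the Dirichlet spectrum of $T$ is at least $\frac14$. Testing the equation against $u$ times a cut-off exponential weight therefore gives
\begin{equation}\label{eq:thin}
\|u\|_{L^2(T_r)}\lesssim e^{-cr}\|u\|_{L^2(T\setminus T_1)}+\|(\Delta-E)u\|_{L^2(T)} .
\end{equation}
With local elliptic estimates this has two consequences. First, for $\lambda^+<\frac14$,
\begin{equation}\label{eq:weyl}
\sum_{\lambda_j\le\lambda^+}|\psi_j|_B^2\lesssim1 .
\end{equation}
Second, suppose that $u$ is Hilbert space valued, $|u|_B\ge1$, and $(\Delta-E)u$ is sufficiently small in $L^2$ near $B$. Then $|u|\gtrsim1$ at some thick point near $B$. The component of $u$ in the direction of this value has $L^2$ norm $\gtrsim1$ near that point. We call this \emph{extracting a thick point}.

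\begin{lem}\label{lem:limit}
Along a sequence with $g\to\infty$, let $x$ be thick points of $X$. A subsequence of $(X,x)$ converges smoothly on compact sets. If $\dist(x,\cP)\to\infty$, the limit has no spectrum below $\frac14$. If $\dist(x,\cP)$ is bounded, the limit is a model, and the convergence holds in a rescaled disc coordinate.
\end{lem}

\begin{proof}
The first case follows from \eqref{eq:nu}, \eqref{eq:iso} and Cheeger's inequality. In the second case, use the Poincar\'e coordinate on a ball $\Omega$ of radius $R_g$ about $x$, and let $F=\cP\cap\Omega$. Then $\rho_{\DD\setminus F}\le\rho_X\le\rho_{\Omega\setminus F}$ on $\Omega$. If $\dist(x,F)\to0$, rescale so that this distance is $1$. Since $x$ is thick, at least two distinct finite limit points then remain. Hyperbolic metrics are continuous under kernel convergence \cite{Hej}.
\end{proof}

Extracting a thick point and passing to the limit gives the following.

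\begin{cor}\label{cor:peak}
Fix $\delta>0$. Suppose that $\|v\|\le1$, $\|(\Delta-E)v\|=o(1)$ and $|v|_B\ge\delta$. Then $B$ is within bounded distance either of an exceptional puncture, or of a pair with $\lambda(d)=E+o(1)$. In the latter case, on bounded neighbourhoods of the pair, $v$ is $o(1)$-close to $c\,\phi_d$ in $L^2$, with $|c|\gtrsim1$.
\end{cor}

\begin{prop}\label{prop:count}
There is $c>0$ such that a.a.s.\ a good surface has $N_I\ge cM$.
\end{prop}

\begin{proof}
Choose a compact interval of boundary lengths for which the eigenvalue of the two-cusp pants is interior to $I$. In the first model, count the geodesics with these lengths that bound two cusps, by the second moment method of \cite{HT1}. For $m=n-O(1)$ we have $V_{g,m+1}/V_{g,m}\sim8\pi^2g$ \cite[Lemma 5.1]{MZ}. With boundedly many non-zero lengths, all bounded, we have $V_{g,m}(\mathbf x)/V_{g,m}\sim\prod\frac{\sinh(x_i/2)}{x_i/2}$ \cite[Theorem 2.5]{He}. So the mean is $\asymp M$, and the expected number of ordered disjoint couples is asymptotic to its square. Each of these geodesics meets boundedly many others. Hence a.a.s.\ there are $\asymp M$ of them, and all but $o(M)$ surround pairs. In the second model the corresponding count of pairs is elementary. Cutting off $\phi_d$ around these pairs gives disjointly supported functions with $\|(\Delta-\lambda(d))v\|=o(\|v\|)$, and the claim follows from the spectral theorem.
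\end{proof}

\subsection{Moving punctures}

Use the Poincar\'e coordinate $w$ about the centre of a cell. Fix a smooth $\chi$ equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. A \emph{move} is a family of maps
\[
\Phi_t(w)=w+t\,re\,\chi(|w-w_0|/r),\qquad|e|=1,\quad|w_0|+4r\le\tfrac34 .
\]
It is \emph{$\varrho$-admissible} if three conditions hold. There is a puncture in $|w-w_0|\le r$. There is none in $r<|w-w_0|<4r$. Finally, either $r\ge\varrho$ or there is a puncture in $4r\le|w-w_0|\le r/\varrho$. Then $\rho_X\asymp_\varrho r^{-2}$ on the annulus $\mathcal A=\{2r\le|w-w_0|\le3r\}$, and the move translates the punctures inside it. A move is \emph{standard} if $r\in2^{-\mathbb N}$, $w_0\in\frac r{10}\mathbb Z^2$ and $e\in\{1,i\}$. A set of at most $k_1$ punctures has boundedly many standard $\varrho$-admissible moves.

Let $P\subset\cP$ contain the punctures that are translated. Pull back the hyperbolic metric of $\Phi_t(X)$ to $X$ and write it as $e^{2\sigma_t}\hat g_t$, where $\hat g_t$ has area measure $\mu_X$. Then $\hat g_t$ is the metric of $X$ outside $\mathcal A$, and it depends analytically on $t$ with uniform bounds. The operator $\Delta+2$ is uniformly invertible on H\"older spaces of the universal cover. So the implicit function theorem, applied to the curvature equation, shows that $\sigma_t$ is analytic in $t$, with $\sigma_t=t\dot\sigma+O(t^2)$ uniformly. Moreover,
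\begin{equation}\label{eq:sigma}
|\sigma_t|\lesssim|t|\,\omega_P,\qquad|\dot\sigma|\lesssim\min\{\omega_P,e^{-\dist_X(\cdot,\mathcal A)}\}.
\end{equation}
The bounds by $\omega_P$ are proved like \eqref{eq:nu}, because $(\Delta_Y+V)\sigma_t=0$ with $V\ge2$ outside the support of the move. The last bound holds because $(\Delta_X+2)\dot\sigma$ is bounded and supported in $\mathcal A$. Put
\[
Q_t(u,v)=D_{\hat g_t}(u,v)-E\int uv\,e^{2\sigma_t}\dd\mu_X,\qquad\dot Q=\partial_tQ_t|_{t=0}.
\]

The same construction applies on a model. If $\phi$ is an eigenfunction there with eigenvalue $E$, then $\dot Q(\phi,\phi)$ depends only on the velocities of the punctures. Indeed, changing the cutoff changes it by a term $Q_0(\phi,\cdot)=0$. Analytic perturbation theory also shows that $\lambda(d)$ is real analytic. It is not constant, so its critical points are isolated.

\begin{defn}
An energy $E$ is \emph{regular} if, for every model and every real $L^2$ eigenfunction $\phi\ne0$ with eigenvalue $E$, moving some puncture gives $\dot Q(\phi,\phi)\neq0$.
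\end{defn}

\begin{lem}
Almost every $E$ is regular. If $\lambda(d)$ is regular, then $\lambda'(d)\neq0$.
\end{lem}

\begin{proof}
Locally in $F$, the Laplacian on an isolated part of the spectrum is a smooth family of symmetric matrices $H(F)$. A non-regular energy is a critical value of $(F,v)\mapsto\langle H(F)v,v\rangle$, with $v$ on the unit sphere. Countably many such families suffice, so Sard's theorem applies. The second claim holds because the eigenvalue of $Z_d$ depends only on $d$.
\end{proof}

\subsection{A Wegner estimate}

Let $K$ and $R_*$ be large constants. A \emph{cluster} is a component of $\cP$ for the relation $\dist\le R_*$. It has at most $k_1$ punctures. For a cluster or a pair $P$, put
\[
a_P(u)^2=\int\omega_P|u|^2\dd\mu_X,\qquad w_P=\min\{1,K\omega_P\}.
\]
We will use the elementary inequality
\begin{equation}\label{eq:w}
\min\{\vt,\omega_P\}\le\max\{\vt,K^{-1}\}\,w_P\qquad(\vt>0).
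\end{equation}
Given $A\ge1$, $\kappa\in[0,1]$ and $E$, a \emph{$\tau$-quasimode} at $P$ is a real function $u$ with
\[
a_P(u)=1,\qquad\int(w_P+\kappa)u^2\dd\mu_X\le A,\qquad\int\frac{((\Delta-E)u)^2}{\omega_P+\kappa}\dd\mu_X\le\tau^{-2}.
\]

\begin{prop}\label{prop:wegner}
Fix $A$ and a regular $E_0$. There is a neighbourhood of $E_0$ such that the following hold for all $E$ in it and all $\kappa$, once $K,R_*$ are large and then $\tau,g$ are large.
\begin{enumerate}
\item No cluster with one puncture has a $\tau$-quasimode.
\item Fix $X^c$ and a cell $B$. The set of $P$ with $p_1\in B$, such that $X^c\setminus P$ is good and $P$ is a cluster with a $\tau$-quasimode, has $W$-measure $O(1/\tau)$.
\end{enumerate}
Also, let $\cD$ be a compact interval on which $\lambda'\neq0$. For any $E$, $X^c$ and $\gamma$, the set of $d\in\cD$ for which $(\gamma,d)$ is a pair with a $\tau$-quasimode has measure $O(1/\tau)$.
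\end{prop}

\begin{proof}
\emph{Step 1.} We claim that there are $\varrho,c_0>0$ such that every quasimode has a standard $\varrho$-admissible move with $|\dot Q(u,u)|\ge c_0$. Otherwise take counterexamples with $K,R_*,\tau,g\to\infty$, $E\to E_0$ and $\varrho,c_0\to0$. By \eqref{eq:w}, most of $a_P(u)$ comes from a bounded neighbourhood of $P$. Extract a thick point there and apply Lemma \ref{lem:limit}. Since $w_P=1$ on larger and larger balls, $u$ converges to a non-zero $L^2$ eigenfunction $\phi$ on a model, with eigenvalue $E_0$. All punctures of the model come from $P$, and there must be at least two. This proves 1.

By regularity, a small move of some puncture of the model, in the direction $1$ or $i$, has $\dot Q(\phi,\phi)\ne0$. It can be taken to be a limit of standard moves which are $\varrho$-admissible for a fixed $\varrho$. Both $u$ and $\dot\sigma$ converge on compact sets, the former in $H^1$. By \eqref{eq:sigma} and \eqref{eq:w}, the remaining part of $\int\dot\sigma u^2$ is uniformly small. So $\dot Q(u,u)\to\dot Q(\phi,\phi)$, a contradiction. For pairs with $d\in\cD$, the same argument shows that the radial move of the second puncture works.

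\emph{Step 2.} Fix a move. Consider a line of configurations $P(t)$ related by its translation, with $t$ in a bounded interval. We show that the set of $t$ having a quasimode with $|\dot Q(u,u)|\ge c_0$ has measure $O(1/\tau)$.

Let $\vt>0$ be small, and restrict $t$ to an interval of length $\vt$. Pull the quasimodes back to one surface and use the norm
\[
\Bigl(\int_{\mathcal A}|\nabla u|^2+a_P(u)^2\Bigr)^{1/2}.
\]
If $K$ and $\tau$ are large, they are covered by boundedly many sets of diameter $O(\vt)$. Indeed, \eqref{eq:w} controls the region far from $P$, and \eqref{eq:thin} controls the deep thin parts. The remaining region has bounded geometry and bounded area, and the quasimodes are bounded in $H^2$ there.

Let $u_1,u_2$ be in the same set, at parameters $t_1,t_2$. By \eqref{eq:sigma} and \eqref{eq:w},
\[
(Q_{t_2}-Q_{t_1})(u_1,u_2)=(t_2-t_1)\bigl(\dot Q(u_1,u_1)+O(\vt+K^{-1})\bigr).
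\]
On the other hand, let $f_i$ be $\Delta-E$ applied to $u_i$ in its own metric. The left side equals $\langle u_1,f_2\rangle_{t_2}-\langle f_1,u_2\rangle_{t_1}$, which is $O(1/\tau)$ by Cauchy--Schwarz with weight $\omega_P+\kappa$. Hence $|t_1-t_2|\lesssim1/\tau$. This proves the claim, and with it the statement about pairs.

\emph{Step 3.} Let $\Omega$ be a disc of bounded radius containing all the relevant clusters well inside it. Replacing each $X_i$ by the plane domain $X_i\cap\Omega$ increases $W$ and keeps its total mass bounded. By Beardon and Pommerenke \cite{BP}, the hyperbolic length density of a plane domain at $w$ is comparable to $\bigl(\delta(w)(1+\beta(w))\bigr)^{-1}$. Here $\delta(w)$ is the distance to the boundary, and $\beta(w)$ is the infimum of $\bigl|\log|(w-a)/(b-a)|\bigr|$ over nearest boundary points $a$ and all boundary points $b$. A Euclidean bi-Lipschitz map changes this expression by a bounded factor. So the density of the enlarged measure changes by a bounded factor along a short line, while Lebesgue measure is preserved.

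By Step 2 and Fubini's theorem, the configurations assigned to a given move in Step 1 have measure at most $C/\tau$ times that of a slight enlargement of the set where the move is admissible. These enlargements have bounded overlap over the standard moves. Summing proves 2.
\end{proof}

Given $\eta=o(1)$, divide the energy axis into \emph{windows} $J$ of length $\eta$, and let $\mathcal H_J$ be the real span of the $\psi_j$ with $\lambda_j\in J$. Given $\delta>0$, call $(P,J)$ \emph{resonant} if $P$ is a pair and $a_P(v)\ge\delta$ for some unit $v\in\mathcal H_J$. Then $v/a_P(v)$ is a $(\delta/\eta)$-quasimode at the centre of $J$, with $\kappa=1$ and $A=2\delta^{-2}$. Lemma \ref{lem:insert} and the last part of Proposition \ref{prop:wegner} give the following.

\begin{cor}\label{cor:palm}
Let $\lambda'\ne0$ on $\cD$. To each good cavity with $n-2$ punctures assign a set of couples $(\gamma,J)$, with $J$ meeting $I$, whose expected proportion is at most $\vt$. Then, on good surfaces, the expected number of resonant $(P,J)$ with $d\in\cD$ and $(\gamma,J)$ in the set assigned to $X\cup P$ is $O(\vt M)$.
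\end{cor}

\subsection{The resolvent and the cavity}

Choose a compact interval $I^+$ containing $I$ in its interior and satisfying the same hypothesis in Theorem \ref{thm:main} or \ref{thm:iid}. For $z=E+i\eta$, with $E$ near $I$, put $G=(\Delta_X-z)^{-1}$ and
\[
\Psi=(\psi_j)_{\lambda_j\in I^+},\qquad U=\Bigl(\frac{\psi_j}{\lambda_j-z}\Bigr)_{\lambda_j\in I^+}.
\]
Then $(\Delta-z)U=\Psi$ and $\eta|U|_B\le|\Psi|_B\lesssim1$. If $\|h\|\le1$, then $Gh$ is a component of $U$, multiplied by a number of modulus at most $1$, plus a function of norm $O(1)$.

Functions on the cavity can be integrated against $\nu$. Near $P$ the cavity has bounded geometry, so elliptic estimates bound them pointwise. Elsewhere we use \eqref{eq:nu}. Finally, for $v\in\mathcal H_J$, splitting $\mu_X=\mu^c+\nu$ gives
\begin{equation}\label{eq:cavity}
D(v,f)-z\int vf\dd\mu^c=\int(\Delta v-zv)f\dd\mu^c+\int(\Delta v)f\dd\nu\qquad(f\in H^1(Y)),
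\end{equation}
where $\Delta=\Delta_X$.

\section{Localization}

In this section we prove part 1 of Theorem \ref{thm:main} in both models. For $E=s(1-s)\in I^+$ with $s>\frac12$, we have $s>2\alpha-1$. So we can fix $q\in(1,2)$ with
\[
1/s<q<1/(2\alpha-1)\qquad\text{throughout }I^+ .
\]
The first inequality says that $E<(q-1)/q^2$.

\subsection{Reduction to dominant clusters}

\begin{lem}\label{lem:background}
For $E\in I^+$ and small $\eta\ge0$, the operator $(\Delta_Y-z)^{-1}$ is uniformly bounded on $L^q(Y)$, also for Hilbert space valued functions.
\end{lem}

\begin{proof}
By a Neumann series and the Marcinkiewicz--Zygmund theorem, we may take $z=E$ and real functions.

In the second model, split the resolvent kernel of $\mathbb H$ into the shells $k\le\dist<k+1$. The $k$th piece has norm $O(e^{(1-s)k})$ on $L^1(Y)$. By (G1) it has norm $O((k+1)e^{(1/2-s+o(1))k})$ on $L^2$ functions of mean zero. Interpolation gives $O((k+1)e^{(1/q-s+o(1))k})$ on $L^q$ functions of mean zero, which is summable. Constants cause no difficulty, since $E\gtrsim1$.

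In the first model, let $(\Delta_Y-E)u=f$, and put $\mathsf F=g^{1-1/q}\|f\|_q$. Choose $t$ so that $\Omega=\{|u|>t\}$ has area at most $\delta g$ and $\{|u|\ge t\}$ has area at least $\delta g$. For small $\delta$, \eqref{eq:iso} shows that the first Dirichlet eigenvalue $\lambda_0$ of $\Omega$ is as close to $\frac14$ from below as we wish, or larger. The Dirichlet resolvent $G_\Omega$ at $E$ is positive and has $L^2$ norm at most $5$. It is bounded on $L^q$, because
\[
\langle\Delta v,v^{q-1}\rangle\ge\frac{4(q-1)}{q^2}\lambda_0\|v\|_q^q\qquad(v\ge0).
\]
The function $w=(|u|-t)_+$ satisfies $w\le G_\Omega(|f|+Et)$. Hence
\[
\|w\|_q\lesssim\|f\|_q+tg^{1/q},\qquad\int w\le5Et\area\Omega+C\mathsf F .
\]
Let $v$ be $u$ truncated at $\pm t$, so that $\|v\|_2^2\ge t^2\delta g\ge t^2\area\Omega$. Then
\[
D(v)=E\|v\|_2^2+Et\int w+\int fv\le2E\|v\|_2^2+Ct\mathsf F .
\]
Since $E\int u=-\int f$, we also have $|\int v|\le5Et\area\Omega+C\mathsf F$. The Poincar\'e inequality, with $\lambda_1(Y)\ge8\lambda_*\geq8E$, now gives $\|v\|_2\lesssim g^{-1/2}\mathsf F$. Thus $\|v\|_q$ and $tg^{1/q}$ are $O(\|f\|_q)$, and so is $\|u\|_q$.
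\end{proof}

Call a cluster $P$ \emph{dominant} for $u$ if $\int w_P|u|^2\dd\mu_X\le A\,a_P(u)^2$.

\begin{lem}\label{lem:dom}
There is $A$ such that, for all fixed $K,R_*$, all large $g$ and all $\lambda_j\in I^+$,
\[
\sum_B|U|_B^q\lesssim g+\sum_{P\text{ dominant for }U}a_P(U)^q,\qquad1\lesssim\sum_{P\text{ dominant for }\psi_j}a_P(\psi_j)^2 .
\]
The implied constants do not depend on $K$ or $R_*$.
\end{lem}

\begin{proof}
On $Y$, the function $(\Delta_Y-z)U$ is the measure $\Psi\mu_X+zU(\mu_X-\mu_Y)$. By \eqref{eq:nu} with $P=\cP$, its total variation on $B$ is $O(1+\omega_\cP(B)|U|_B)$. The kernel of $(\Delta_Y+1)^{-1}$ has a logarithmic singularity and integrable decay. It therefore turns an $\ell^q$ bound on these variations into an $\ell^q$ bound on the $L^2(B,\mu_Y)$ norms. The resolvent identity and Lemma \ref{lem:background} give the same property for $(\Delta_Y-z)^{-1}$. Using \eqref{eq:nu} again,
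\[
\sum_B|U|_B^q\lesssim g+\sum_B\omega_\cP(B)^{q/2}|U|_B^q .
\]
By \eqref{eq:omega}, cells at a large distance from $\cP$ can be absorbed into the left side. The others contribute $O(\sum_Pa_P(U)^q)$.

By (G3), $\sum_Pw_P(B)^{q/2}\lesssim1+o(1)$ for each $B$. So the non-dominant clusters contribute $O(A^{-q/2}\sum_B|U|_B^q)$, which is absorbed for large $A$. For $\psi_j$, run the same argument with $q=2$, $z=\lambda_j$ and no source term.
\end{proof}

\subsection{A moment bound}

\begin{prop}\label{prop:moment}
Every regular $E_0\in I$ has a closed neighbourhood $I_1$ with the following property. Define $\eta$ by $\eta^{1-q}M=cg$, with $c>0$ small. Then
\[
\mathsf S_m:=\EE_m\Bigl[\good\sum_B|U|_B^q\Bigr]\lesssim g\qquad\text{for all }E\in I_1\text{ and }m\le n .
\]
\end{prop}

\begin{proof}
Fix a cavity and a cell with centre $x$. Put
\[
b=C_1\Bigl(1+\sum_B\omega_x(B)|U^c|_B^2\Bigr)^{1/2},
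\]
where the norms are taken in the cavity and $C_1$ is large in terms of $K,R_*$. By \eqref{eq:omega}, the sum of $b^q$ over all cells is $O(g+\sum_B|U^c|_B^q)$.

Let $P$ be a dominant cluster with $p_1$ in this cell. Suppose that $a:=a_P(U)\ge\tau b$, with $\tau$ large. By \eqref{eq:w}, we can extract a thick point near $P$. This gives a component $u=Gh$ of $U$, with $\|h\|=1$ and $a_P(u)\gtrsim a$, where the constant depends only on $A$. Let $u^c=G^ch$ and $v=u-u^c$. Then
\[
(\Delta-z)v=f:=\frac{\mathrm d\nu}{\mathrm d\mu_X}(h+zu^c),\qquad\int w_P|u^c|^2\dd\mu_X\le b^2,\qquad\int\frac{|f|^2}{\omega_P}\dd\mu_X\le b^2 .
\]
Thus $a_P(v)\asymp a$ and $\int w_P|v|^2\dd\mu_X\lesssim a^2$. Taking imaginary parts in $\langle f,v\rangle$ gives $\eta\|v\|^2\le b\,a_P(v)$, and in particular $a\lesssim b/\eta$.

It follows that a multiple of $\operatorname{Re}v$ or $\operatorname{Im}v$ is a $c'\tau$-quasimode with $\kappa=\min\{1,\tau\eta\}$. Its constants depend only on $A$. We choose $I_1$, $K$ and $R_*$ by applying Proposition \ref{prop:wegner} with these constants.

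For clusters with one puncture we conclude that $a\lesssim b$. For larger ones, the dominant configurations with $a\ge\tau b$ have $W$-measure $O(1/\tau)$, and there are none for $\tau\ge C/\eta$. So the integral of $a^q$ over dominant configurations is $O(\eta^{1-q}b^q)$. Lemmas \ref{lem:dom} and \ref{lem:insert} now give
\[
\mathsf S_m\le Cg+C\Bigl(\frac ng+\eta^{1-q}\frac{n^2}{g^2}\Bigr)\Bigl(g+\max_{m'<m}\mathsf S_{m'}\Bigr).
\]
The first bracket is $c+o(1)$. Choose $c$ small and use induction on $m$.
\end{proof}

Since $q<1/(2\alpha-1)$, the quantity $\eta M$ is a negative power of $g$, up to a constant. Put $m_J(B)=\sum_{\lambda_j\in J}|\psi_j|_B^2$, and take $E$ to be the centre of $J\subset I_1$. Then $m_J(B)\lesssim\eta^2|U|_B^2$, so with any number $m\le n$ of punctures,
\begin{equation}\label{eq:window}
\EE_m\Bigl[\good\sum_Bm_J(B)^{q/2}\Bigr]\lesssim\eta^qg\asymp\eta M .
\end{equation}
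As $m_J(B)\lesssim1$, the expected number of eigenvalues in $J$ is also $O(\eta M)$.

\subsection{Proof of part 1 of Theorem \ref{thm:main}}

By Proposition \ref{prop:count}, it suffices to show, for every $\vt>0$, that the expected number of non-localized eigenfunctions on good surfaces is at most $\vt M+o(M)$.

\emph{Removing the non-regular energies.} The interiors of the intervals $I_1$ cover $I$ apart from a compact null set. Let $I'$ be a small neighbourhood of this set. Suppose that $P$ is dominant for $\psi_j$, with $\lambda_j\in I'$ and $K,R_*$ large. By the limit argument in Step 1 of Proposition \ref{prop:wegner}, either $|P|\ge3$, or $|P|=2$ and $\lambda(d)$ is close to $\lambda_j$. By \eqref{eq:weyl}, $\sum_ja_P(\psi_j)^2\lesssim1$. So Lemma \ref{lem:dom} bounds the number of eigenvalues in $I'$ by a constant times the number of such clusters. Since $\lambda(d)$ is analytic and not constant, Lemma \ref{lem:insert} makes its expectation an arbitrarily small multiple of $M$, up to $o(M)$.

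By compactness, it remains to treat the windows in a closed interval $I_0$ interior to one $I_1$. We may assume that $I_1$ is so short that $\lambda'\ne0$ near $\lambda^{-1}(I_1)$.

\emph{Quiet windows.} Fix a good cavity, and let $x$ be the base point of $\gamma$. Call $(\gamma,J)$ \emph{quiet} if the cavity has no eigenvalue within $\eta\log g$ of $J$, and
\[
\sum_{J'\cap I_1\neq\emptyset}\frac{\bigl(\sum_B\omega_x(B)m^c_{J'}(B)\bigr)^{1/2}}{\eta+\dist(J,J')}\le\frac1{\log g}.
\]
Shrinking $I_1$ slightly, we may use \eqref{eq:window} for all these $J'$. Each numerator is non-zero with probability $O(\eta M)$. Its $q$th moment, averaged over $x$, is $O(\eta^q)$. By H\"older's inequality, the sum has mean $O((\eta M)^{1-1/q}\log g)$. Hence the expected proportion of non-quiet $(\gamma,J)$ is $o(1)$. By Corollary \ref{cor:palm}, the expected number of resonant, non-quiet $(P,J)$ is $o(M)$.

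\emph{A quiet resonance localizes the whole window.} Let $(P,J)$ be resonant and quiet, and let $v\in\mathcal H_J$ be any unit vector. Let $\Pi^c$ be the spectral projection of the cavity onto $I_1$. Apply \eqref{eq:cavity} with $z=E$ and $f=\psi_j^c$, and divide by $\lambda_j^c-E$. The two conditions for quietness bound the two terms on the right, and give $\|\Pi^cv\|=o(1)$.

Let $R\to\infty$ arbitrarily slowly. Some annulus of width $3$ around $P$, at distance between $R/2$ and $R$, carries $O(1/R)$ of the mass of $v$. Let $\chi$ be a cutoff that changes from $0$ near $P$ to $1$ across the middle of this annulus. By \eqref{eq:nu} and Caccioppoli's inequality, $\|(\Delta^c-E)(\chi v)\|=o(1)$. Since $E$ is well inside $I_1$, we get $\chi v=\Pi^c(\chi v)+o(1)$. Therefore, in $L^2(\mu^c)$,
\[
\|\chi v\|^2\le\langle\chi v,v\rangle=\langle\chi v,\Pi^cv\rangle+o(1)=o(1).
\]
So $v$ has mass $1-o(1)$ within distance $R+3$ of $P$. By \eqref{eq:thin}, the same holds within $X$-distance $O(R)$ of the geodesic surrounding $P$.

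\emph{Counting the other eigenvalues.} The number of eigenvalues in $J$ is $\sum_Bm_J(B)$. Sum this over the windows with no quiet resonance. By \eqref{eq:window}, the terms with $m_J(B)\le\delta'$ contribute $O(\delta'^{\,1-q/2}M)$ in expectation.

If $m_J(B)>\delta'$, extract a thick point and apply Corollary \ref{cor:peak}. Then $B$ is within bounded distance of an exceptional puncture, or of a pair $P$ with $(P,J)$ resonant for some $\delta=\delta(\delta')$. By \eqref{eq:weyl}, each exceptional puncture contributes $O(1)$ over all windows, and each non-quiet resonance contributes $O(1)$. Their total is $o(M)$ in expectation. Since $\delta'$ is arbitrary, the proof is complete. \qed

\section{Delocalization}

We now prove part 2 of Theorem \ref{thm:main} in both models. Here $s<2\alpha-1$ on $I^+$, so we can fix $q$ and $q_1$ with
\[
1/(2\alpha-1)<q<q_1<1/s\qquad\text{throughout }I^+ .
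\]
We take $\eta=g^\ep/M$, and $E$ is always the centre of a window. A cell is \emph{far} if its distance from $\cP$ is at least $R_g$. All but $ng^{C\ep}=o(g)$ cells are far.

\subsection{Typical values of the resolvent}

The following lemma is a form of unique continuation at infinity; compare \cite{Ma}.

\begin{lem}\label{lem:rellich}
A solution of $\Delta u=s(1-s)u$ on a half-plane of $\mathbb H$ that lies in $L^{q_1}$ is zero.
\end{lem}

\begin{proof}
Take the half-plane to be $\{x^2+y^2<9,\ y>0\}$. For $\chi$ supported in $[-1,1]$, put $v_\chi(y)=\int u(x,y)\chi(x)\dd x$. The mean value inequality gives $|v_\chi(y)|\lesssim\|\chi\|_\infty y^{1/q_1}$ for $y\le1$. Also
\[
y^2v_\chi''+s(1-s)v_\chi=-y^2v_{\chi''}.
\]
The homogeneous solutions $y^s$ and $y^{1-s}$ decay more slowly than $y^{1/q_1}$. So $v_\chi$ is obtained from $-v_{\chi''}$ by variation of constants from $y=0$. This operator has a positive kernel, and it sends $y^a$ to $y^{a+2}/\bigl((a+2-s)(a+1+s)\bigr)$. Iterating,
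\[
|v_\chi(y)|\lesssim\|\chi^{(2k)}\|_\infty\,y^{2k}/(2k)!\,.
\]
Take $[a,b]\subset[-\frac12,\frac12]$. Let $\chi_k$ be its indicator function convolved with $2k+2$ uniform probability densities on $[-\frac1{10k},\frac1{10k}]$. Then $\|\chi_k^{(2k)}\|_\infty\le(10k)^{2k}$, and $\chi_k$ tends to the indicator function in $L^1$. Hence $\int_a^bu(x,y)\dd x=0$ for all small $y$. So $u$ vanishes on an open set, and therefore everywhere.
\end{proof}

\begin{prop}\label{prop:typical}
There is $t\gtrsim\log g$ such that
\begin{equation}\label{eq:upper}
\#\{B\text{ far}:|U|_B\ge yt\}\lesssim gy^{-q}\qquad\text{for all }y>0,
\end{equation}
and such that one of the following holds:
\begin{enumerate}
\item[(a)] $t=\log g$, and $|U|_B\le g^{1/q}\log g$ for every far cell;
\item[(b)] $|U|_B\ge t$ for at least $cg$ far cells.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathsf N_r=\sup_tt\cdot\#\{B:\dist(B,\cP)\ge r,\ |U|_B\ge t\}^{1/q}$. If $\mathsf N_{R_g}\le g^{1/q}\log g$, we have \eqref{eq:upper} and (a).

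Otherwise, fix $R_1$ large in terms of $\ep_0$ and $k_1$. The function $\mathsf N_r$ is non-increasing and at most $g^3$. So some $r\in[R_g/2,R_g-R_1]$ has $\mathsf N_r\lesssim\mathsf N_{r+R_1}$. Let $t$ attain $\mathsf N_{r+R_1}$, and let $m$ be the corresponding number of cells. Then $t\gtrsim\log g$, and the number of cells at distance at least $r$ from $\cP$ with $|U|_B\ge yt$ is $O(my^{-q})$. It remains to prove that $m\gtrsim g$. Suppose that $m=o(g)$ along a sequence.

Put $\varphi(y)=\min\{y,y^{q_1}\}$. Since $1<q<q_1$, the last bound and elliptic estimates give
\begin{equation}\label{eq:orlicz}
\int_{\dist(\cdot,\cP)\ge r+3}\varphi(|U|/t)\dd\mu_Y\lesssim m .
\end{equation}
The source $\Psi$ is harmless here because $mt^q\gtrsim g$. Let $S$ be a maximal $R_1$-separated set of centres of the $m$ cells, so that $|S|\asymp m$.

Fix $L$, and consider the edges of length at most $2L$ in the Delaunay graph of $S$. They form an embedded graph with geodesic edges and $O_L(m)=o(g)$ edges in all. Take a component with $v$ vertices and $e$ edges, and straighten a regular neighbourhood of it. Every complementary disc has at least three sides, so the resulting subsurface has
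\[
e/3-v\le|\chi|\le e,\qquad\text{boundary length}\le4Le .
\]
By (G2) with $100L$ in place of $L$, we have $|\chi|\le e/25$. Hence $e\le3.5v$. At least half of the points $x\in S$ therefore have degree at most $14$.

For such an $x$, lift its Voronoi cell to $\DD$. Within the ball of radius $L$ about $x$, the cell is the complement of at most $14$ half-planes. By (G2), the loops at $x$ shorter than $R_1$ generate a cyclic or trivial group. They account for at most two of these half-planes, which leave free an angle of at least $c(\ep_0)$ at $x$. The others are at distance at least $R_1/2$ from $x$.

By (G3), at most $k_1$ of the balls of radius $r+3$ about lifts of punctures meet the ball of radius $L$. They are at distance at least $R_1-5$ from $x$. A convex set at distance $R$ subtends an angle $O(e^{-R})$. So, by the choice of $R_1$, the cell contains a sector with apex $x$, radius $L$ and angle $\gtrsim1$ that avoids all these balls. Let $\Omega_x$ be the union of this sector with the ball of radius $2$ about $x$.

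The sets $\Omega_x$ project to $Y$ with bounded multiplicity. By \eqref{eq:orlicz}, some $x$ has $\int_{\Omega_x}\varphi(|U|/t)\lesssim1$, with a constant independent of $L$. Let $L\to\infty$ slowly, and take a component of $U/t$ that is $\gtrsim1$ at a point of the cell centred at $x$. Since $t,r\to\infty$, a subsequence converges to a non-zero solution $u$ of $\Delta u=Eu$ on the union of a disc and an infinite sector in $\mathbb H$, with $\int\varphi(|u|)<\infty$. On a half-plane well inside the sector, $u$ is bounded by the mean value inequality, and so lies in $L^{q_1}$. This contradicts Lemma \ref{lem:rellich}.
\end{proof}

\begin{lem}\label{lem:visible}
Fix $\delta>0$ and a compact range of $d$. In case (a), for large $g$, every pair $P$ in this range satisfies $a_P(\eta Gh)\le\delta$ whenever $\|h\|\le1$.
\end{lem}

\begin{proof}
Suppose not, and put $u=\eta Gh$. Then $\|u\|\le1$ and $\|(\Delta-E)u\|\le2\eta$. So $u$ is close to $c\phi_d$ near $P$, with $|c|\gtrsim1$, as in Corollary \ref{cor:peak}. Let $\bar u(y)$ be the mean of $u$ on the curve at $X$-distance $y$ outside the geodesic surrounding $P$. By (G3) and \eqref{eq:nu}, for $y\le3R_g$ this curve is embedded and lies at distance $y+O(1)$ from $P$. We have
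\[
\bar u''+\tanh(y)\bar u'+E\bar u=O(\eta)\quad\text{in }L^1(\mathrm dy),
\]
and $|\bar u(1)|\gtrsim1$ because $\phi_d>0$. By Gronwall's inequality, $|\bar u|+|\bar u'|\ge g^{-C\ep}$ near $y=2R_g$. Hence some far cell has $|U|_B\ge g^{-C\ep}/\eta\geq Mg^{-C\ep}$, with a larger $C$ in the last term. For small $\ep$ this contradicts (a), since $2\alpha-1>1/q$.
\end{proof}

\subsection{Coupling to an inserted pair}

For $x\in Y$, put
\[
\Theta_R(x)=\sum_{\dist(B,x)\ge R}\omega_x(B)|U|_B .
\]
This sum includes the cells near the punctures.

\begin{lem}\label{lem:tail}
There is $\xi>\frac12$ such that, for all but a proportion $o(1)$ of the windows, the mean of $\Theta_R^\xi$ over $Y$ is $O(e^{-(2\xi-1)R}t^\xi)$.
\end{lem}

\begin{proof}
Take $\xi<q/2$ close to $\frac12$. By \eqref{eq:omega}, it suffices to prove that $\sum_B|U|_B^\xi\lesssim gt^\xi$. For the far cells this follows from \eqref{eq:upper}.

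The other cells lie in the components $\mathcal C$ of the $(R_g+5)$-neighbourhood of $\cP$. There are at most $n$ of these, each meeting at most $g^{C\ep}$ cells. Let $\Gamma_{\mathcal C}=\|\mathbf 1_{\mathcal C}G\mathbf 1_{\mathcal C}\|$, and let $u_{\mathcal C}$ be the maximum of $1+|U|_B$ over the far cells meeting $\mathcal C$. Cut off $U$ at distance between $R_g+2$ and $R_g+4$ from $\cP$, and apply $G$ to the resulting equation. This bounds $|U|_B$ by $g^{C\ep}\Gamma_{\mathcal C}u_{\mathcal C}$ on the non-far cells in $\mathcal C$.

We have $\Gamma_{\mathcal C}\le1/\eta\le g$, and
\[
\Gamma_{\mathcal C}\lesssim1+\sum_{\lambda_j\in I^+}\frac{\|\psi_j\|_{L^2(\mathcal C)}^2}{|\lambda_j-z|}.
\]
By \eqref{eq:weyl}, the mean of the right side over the windows is at most $g^{C\ep}$. So for all but a proportion $o(1)$ of the windows, $\sum_{\mathcal C}\Gamma_{\mathcal C}^{2\xi}\le ng^{C\ep+2\xi-1}$. Also $\sum_{\mathcal C}u_{\mathcal C}^{2\xi}\lesssim gt^{2\xi}$ by \eqref{eq:upper}. By Cauchy--Schwarz, the non-far cells contribute at most $g^{C\ep+\xi-1/2}\sqrt{ng}\,t^\xi=o(gt^\xi)$.
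\end{proof}

Let $\mathfrak m_d=\phi_d\,(\mu_{Z_d}-\mu_\DD)$. This is a positive measure on $\DD$.

\begin{lem}\label{lem:overlap}
Suppose that (b) holds and $\lambda(d)=E$. For every $\vt>0$ there is $c>0$ such that, for large $R$ and then large $g$, all but a proportion $\vt$ of the frames $\gamma$ satisfy
\[
\Bigl|\int_{B(0,R)}U\circ\gamma\dd\mathfrak m_d\Bigr|\ge ct .
\]
\end{lem}

\begin{proof}
We first describe $\mathfrak m_d$ near $\partial\DD$. There the uniformizing coordinate of the funnel extends across the circle by reflection. So $\rho_{Z_d}/\rho_\DD-1$ is $(1-|w|^2)^2$ times a function that is real analytic across the circle. By the Patterson--Sullivan formula, $\phi_d$ is $(1-|w|^2)^s$ times such a function. Thus $\mathrm d\mathfrak m_d/\mathrm d\mu_\DD$ is $(1-|w|^2)^{2+s}$ times such a function.

Let $u\neq0$ solve $\Delta u=Eu$ on $\DD$, with $|u|\lesssim e^{\dist(0,\cdot)}$. For $\gamma'\in\mathrm{PSL}_2(\mathbb R)$, put
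\[
\Lambda_u(\gamma')=\int u\circ\gamma'\dd\mathfrak m_d .
\]
This converges absolutely, and it is real analytic in $\gamma'$. Indeed, on a large compact disc we use the analyticity of $u$. Outside it we change variables and use the description of $\mathfrak m_d$ just given. By the mean value property, the average of $\Lambda_u$ over rotations on the right is a positive multiple of $u(\gamma'0)$. Hence $\Lambda_u\ne0$ almost everywhere.

By \eqref{eq:upper} and $q>1$, all but a proportion $\vt/4$ of the frames satisfy $|U\circ\gamma|\le C_\vt te^{\dist(0,\cdot)}$ on a ball whose radius tends slowly to infinity. By (b) and (G1), all but a proportion $\vt/4$ have $|U\circ\gamma|\gtrsim t$ at some point within a distance $R_\vt$ of $0$. For the frames with both properties, some component of $U\circ\gamma/t$ is, for large $g$, locally uniformly close to a fixed compact family of non-zero solutions $u$ as above.

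On this family, the truncated integrals converge uniformly to $\Lambda_u$. By compactness, for small $c$ we have $|\Lambda_u(\gamma')|\ge2c$ for all but a proportion $\vt/2$ of the $\gamma'$ in a fixed neighbourhood of the identity. The frame $\gamma\gamma'$ is again uniformly distributed, and the lemma follows.
\end{proof}

\subsection{Proof of part 2 of Theorem \ref{thm:main}}

By Proposition \ref{prop:count}, it suffices to show that, for each $\delta'>0$, the expected number of $\psi_j$ with $\lambda_j\in I$ and $\max_B|\psi_j|_B\ge\delta'$ is $o(M)$ on good surfaces. By Corollary \ref{cor:peak}, each such $\psi_j$ is concentrated near an exceptional puncture or gives a resonant $(P,J)$, for some fixed $\delta>0$. By \eqref{eq:weyl}, each exceptional puncture or pair accounts for $O(1)$ of them.

We may discard the exceptional punctures. By Lemma \ref{lem:insert}, we may also discard the pairs with $d$ close to a critical point of $\lambda$, at the cost of an arbitrarily small multiple of $M$. So it suffices to count the resonances with $d$ in one compact interval $\cD$, on a neighbourhood of which $\lambda'\ne0$. Call $J$ \emph{crowded} if it has at least $g^{\ep/2}$ such resonances. There are $O(Mg^{-\ep})$ windows, so those that are not crowded have $o(M)$ resonances in total.

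Fix $\vt>0$. Apply Proposition \ref{prop:typical} and Lemmas \ref{lem:tail} and \ref{lem:overlap} to a good cavity. Let $x$ be the base point of $\gamma$. For all but a proportion $O(\vt)$ of the couples $(\gamma,J)$, we have $\Theta_0(x)\le C_\vt t$ and $\Theta_R(x)\le C_\vt e^{-c'R}t$, and in case (b) also the conclusion of Lemma \ref{lem:overlap}. Here $R$ is a large constant chosen after $\vt$, and in that lemma we use the solution of $\lambda(d)=E$ near $\cD$. We claim that no such couple comes from a resonant $(P,J)$ with $J$ crowded. Corollary \ref{cor:palm} then bounds the expected number of resonances in crowded windows by $O(\vt M)$, and the theorem follows.

\emph{Case (b).} Let $v\in\mathcal H_J$ be a unit vector with $a_P(v)\ge\delta$. Apply \eqref{eq:cavity} with $f=\psi_j^c$ and divide by $\lambda_j^c-z$. Since $\|\Delta v-zv\|\le2\eta$, we get
\[
\Bigl|\int U^c\,\Delta v\dd\nu\Bigr|\le3 .
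\]
Near $P$, the function $v$ is close to $c_1\phi_d$ with $|c_1|\gtrsim1$. By Lemma \ref{lem:limit} and \eqref{eq:thin}, on $B(x,R)$ the measure $(\Delta v)\nu$ is $o(1)$-close in total variation to $Ec_1\mathfrak m_d$, transported by $\gamma$. Outside this ball, its contribution to the integral is $O(\Theta_{R-1}(x))$, by \eqref{eq:nu}. Choosing the constant $R-1$ in the bound on $\Theta$, we obtain
\[
ct\lesssim1+C_\vt e^{-c'R}t+o(t).
\]
Since $t\to\infty$, this is impossible for large $R$.

\emph{Case (a).} Define $\mathsf L:\mathcal H_J\to L^2(\mu^c)$ by letting $\mathsf Lv$ be $G^c$ applied to the measure $(\Delta v)\nu$. By \eqref{eq:weyl} and \eqref{eq:nu}, the part of $\mathsf L$ in the spectral subspace of $I^+$ has Hilbert--Schmidt norm $O(1+\Theta_0(x))$. The remaining part has Hilbert--Schmidt norm $O(1)$. Thus $\|\mathsf L\|_{\mathrm{HS}}\lesssim\log g$.

Let $P_i\neq P$ be the other resonant pairs of $J$, with unit vectors $v_i\in\mathcal H_J$. By \eqref{eq:cavity},
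\[
v_i=G^c(\Delta v_i-zv_i)+\mathsf Lv_i .
\]
Measured in the cavity, we still have $a_{P_i}(v_i)\gtrsim\delta$. By Lemma \ref{lem:visible}, the first term on the right has $a_{P_i}=o(1)$. Hence $a_{P_i}(\mathsf Lv_i)\gtrsim\delta$ for every $i$. But $\sum_i\omega_{P_i}\lesssim1$, so
\[
\sum_ia_{P_i}(\mathsf Lv_i)^2\le\sum_i\|\omega_{P_i}^{1/2}\mathsf L\|_{\mathrm{HS}}^2\lesssim(\log g)^2 .
\]
So $J$ is not crowded. This proves the claim, and completes the proofs of Theorems \ref{thm:main} and \ref{thm:iid}. \qed

\end{document}
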